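# Bose–Einstein condensation in the non-compact Heisenberg magnet, up to the exact limiting temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the condensation transition of an interacting Bose gas on the cubic lattice in dimension $d\ge3$. The gas is the $\mathfrak{sl}(2)$ Heisenberg magnet whose bond Hamiltonian is that of the non-compact XXX chain. For every spin $s>0$, its critical density $\rho_c$ is finite if and only if the inverse temperature satisfies $\beta>1/d$. The spontaneous order parameter vanishes for $\rho\le\rho_c$ and equals $\sqrt{(\rho-\rho_c)(\rho+\rho_c+2s)}$ above it. The proof starts from the observation of Frassek, Giardinà and Kurchan that this Hamiltonian generates a Markov process. It needs no small parameter, reflection positivity or Bethe ansatz.

## 1 Introduction

### 1.1 The setting

The phase diagram of the ideal Bose gas is known completely. In three or more dimensions the thermal cloud saturates at a finite density, and beyond that density a condensate grows continuously. For a gas with short-range interactions, even the existence of a condensate in the thermodynamic limit is a classical problem [2]. A further problem is to follow the condensed phase all the way to its boundary. At which temperatures can the gas condense? Does order set in at a single density, and is its onset continuous?

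Frassek, Giardinà and Kurchan [1] showed that the Hamiltonian of the non-compact XXX chain generates a particle process, now called the *harmonic process*, and that its $\mathfrak{sl}(2)$ symmetry produces a duality. They used this to study transport in one dimension. They also remark that a sum over periodic trajectories is a quantum partition function, but do not study the resulting Gibbs state.

The Markov property and the symmetry concern a single bond, so both survive in any dimension. We use them to answer the questions above for the same Hamiltonian on the $d$-dimensional lattice.

### 1.2 The model and relation to previous literature

Reflection positivity gives condensation for hard-core bosons at half filling and low temperature [3, 4]. The transition can be computed when the geometry is removed, as on the complete graph [5, 6]. A recent preprint of OpenAI [7] obtains condensation in the sufficiently dilute hard-sphere gas at some positive temperature. The short-range results among these hold inside the ordered phase and do not reach its boundary. To our knowledge, no exact temperature threshold or exact onset law has been proved for an interacting short-range Bose gas in three dimensions.

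The closest classical result is the symmetry breaking in the hyperbolic sigma model proved by Spencer and Zirnbauer [8]. Work on the harmonic process and its relatives has concerned steady states, intertwinings and spectral gaps [9, 10, 11].

We borrow several tools.

- The harmonic particles can be viewed as independent walkers in a random environment. This is the continuous-time form of the Beta walk of Barraquand and Corwin [12]; see also [1, 10].
- The geometric law of occupation numbers is familiar from loop soups [13].
- Invariance under time reversal, and its combination with currents of finite energy, are Sabot's method for Dirichlet environments [14, 15]. We follow the proof by cycles of Sabot and Tournier [16].
- Our Ward identity is related to identities for Dirichlet environments in [17, 18].

The new steps are the reduction of the interacting Gibbs state to this setting, and estimates that remain sharp in continuous time and in the presence of the other particles.

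### 1.3 Informal description of the main results

**(i)** The critical density is finite exactly when $\beta>1/d$, whatever the spin. The threshold has a simple origin: a pile of $n$ particles stays on one site for a time $\beta$ with weight about $n^{-2d\beta}$, and this has a finite first moment when $\beta>1/d$. The main work is to show that no collective effect does worse (Section 4).

**(ii)** The $U(1)$ symmetry is spontaneously broken exactly when $\rho>\rho_c$. The order parameter is an explicit continuous function of $\rho$ and $\rho_c$ (Section 5.2).

**(iii)** In the canonical ensemble, with no symmetry-breaking field, the zero mode is macroscopically occupied at high density if $\beta>1/d$. It is not so at any density if $\beta\le1/d$ (Section 5.3).

The gas is a special one: its symmetry makes the ground state energy vanish at every density. We make no claim about hard spheres or the Bose–Hubbard model.

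## 2 The non-compact magnet as an interacting Bose gas

### 2.1 Hamiltonian and hopping rates

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$, with origin $o$. Each site carries Bose operators $b_x,b_x^\dagger$, with $n_x=b_x^\dagger b_x$. For $s>0$ put

$$S_+^{[x]}=b_x^\dagger\sqrt{n_x+2s},\qquad S_-^{[x]}=\sqrt{n_x+2s}\;b_x,\qquad S_0^{[x]}=n_x+s .$$

We write $S_\pm,S_0$ for the sums over $\Lambda$, so that $[S_-,S_+]=2S_0$. The total spin $\mathbb S_{xy}$ of two sites takes the values $2s+j$ with $0\le j\le n_x+n_y$. With $\psi$ the digamma function, the Hamiltonian is the sum over nearest-neighbour bonds

$$\mathcal H=\sum_{\{x,y\}}\mathcal H_{xy},\qquad \mathcal H_{xy}=2\big(\psi(\mathbb S_{xy})-\psi(2s)\big). \tag{2.1}$$

It commutes with $S_\pm$ and $S_0$.

We use its matrix elements from [1, Section 2.4]. In the harmonic process, $k$ of the $n$ particles at a site jump to a given neighbour at rate

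$$\varphi(k,n)=\frac1k\,\frac{\Gamma(n+1)\Gamma(n-k+2s)}{\Gamma(n-k+1)\Gamma(n+2s)},\qquad \sum_{k=1}^n\varphi(k,n)=h(n):=\psi(n+2s)-\psi(2s). \tag{2.2}$$

This process is reversible, and $-\mathcal H$ is its symmetrized generator. Explicitly, if $r(\eta,\eta')$ are the jump rates between configurations, then $\mathcal H$ has diagonal entries $2d\sum_xh(\eta_x)$ and off-diagonal entries $-\sqrt{r(\eta,\eta')r(\eta',\eta)}$. Thus the bosons interact through an on-site energy and through correlated hopping.

### 2.2 Statement of the results

Let $Z_N=\operatorname{tr}_Ne^{-\beta\mathcal H}$ be the trace over $N$-particle states. It is non-decreasing in $N$, because $S_+$ is injective and commutes with $\mathcal H$. For $0<z<1$ let $\rho_L(z)$ be the density in the grand canonical state of fugacity $z$.

We have $0\le\mathcal H_{xy}\le2h(n_x+n_y)$, and $h$ grows logarithmically. Removing a fraction $\delta$ of the bonds therefore changes $\mathcal H$ by at most $\varepsilon N+C_\varepsilon\delta|\Lambda|$, for any $\varepsilon>0$. The standard decomposition into cubes [19] then shows that

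$$f(\rho)=\lim_{L\to\infty,\ N/|\Lambda|\to\rho}|\Lambda|^{-1}\log Z_N$$

exists and is concave, and that the pressure is its Legendre transform. The *critical density* $\rho_c$ is the smallest density beyond which $f$ is constant, or $\infty$ if there is none. By Legendre duality,

$$\limsup_{L\to\infty}\rho_L(z)\le\rho_c,\qquad \lim_{z\uparrow1}\,\liminf_{L\to\infty}\rho_L(z)=\rho_c. \tag{2.3}$$

We consider the two usual measures of condensation. For Bogoliubov's quasi-average, put $S_1=(S_++S_-)/2$ and take the state proportional to $\exp(-\beta\mathcal H-\mu S_0+\nu S_1)$. Here $\nu>0$, and $\mu>\nu$ is fixed by requiring the density to be $\rho$. Let $\sigma_L(\rho,\nu)$ be the expectation of $S_1/|\Lambda|$.

For the criterion of Penrose and Onsager [20], put $b=\sum_xb_x$. Let $N_0=\langle b^\dagger b\rangle_N/|\Lambda|$ be the occupation of the zero mode in the canonical state.

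**Main result.** *Let $d\ge3$, $s>0$, $\beta>0$ and $\rho>0$.*

**(a)** *The critical density is finite if and only if $\beta>1/d$. It diverges as $\beta\downarrow1/d$.*

**(b)** *Both $\liminf_L\sigma_L(\rho,\nu)$ and $\limsup_L\sigma_L(\rho,\nu)$ converge, as $\nu\downarrow0$, to*

$$\sigma(\rho)=\begin{cases}0,&\rho\le\rho_c,\\ \sqrt{(\rho-\rho_c)(\rho+\rho_c+2s)},&\rho>\rho_c.\end{cases}$$

**(c)** *Let $L\to\infty$ with $N/|\Lambda|\to\rho$. If $\rho\le\rho_c$, then $N_0/N\to0$. If $\beta>1/d$, there is $\rho_*<\infty$ such that $\liminf N_0/N>0$ for all $\rho>\rho_*$.*

The central estimate, proved in Section 4, is the following. For $\beta>1/d$ there is $C_0=C_0(\beta,s,d)$ such that, for all large $L$ and all $z\in(0,1)$,

$$\rho_L(z)\le C_0\Big(1+\frac1{(1-z)|\Lambda|}\Big). \tag{2.4}$$

### 2.3 Walkers in a random environment

On each oriented bond $(x,y)$ take an independent Poisson process of atoms $(t,u)\in[0,\beta]\times(0,1)$ with intensity

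$$dt\;u^{-1}(1-u)^{2s-1}\,du .$$

Call the whole collection $\omega$. At such an atom, a walker located at $x$ jumps to $y$ with probability $u$. The sum of all the $u$'s is finite, so the walker makes finitely many jumps. We write $P^\omega$ for its law and $A$ for its transition matrix from time $0$ to time $\beta$.

Take several walkers, independent given $\omega$, and average over $\omega$. A specified group of $k$ among the $n$ walkers at $x$ then jumps to $y$ at rate

$$\int_0^1u^{k-1}(1-u)^{n-k+2s-1}du=\frac{\Gamma(k)\Gamma(n-k+2s)}{\Gamma(n+2s)}. \tag{2.5}$$

Multiplying by $\binom nk$ gives (2.2), so the occupation numbers $n(t)$ perform the harmonic process.

Now give weight $z^{|\eta|}$ to each initial configuration $\eta$, restrict to the event $n(\beta)=n(0)$, and normalize. This defines a translation invariant law $\mathbb P$ of the pair $(\omega,n)$. The normalization is $\sum_Nz^NZ_N$, and $\mathbb E\,n_o(0)=\rho_L(z)$. By reversibility, the reversed trajectory $\bar n(t)=n(\beta-t)$ has the same law as $n$. We shall use both conditional laws of $\mathbb P$.

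**The trajectory given the environment.** MacMahon's master theorem gives

$$\sum_\eta\prod_x\zeta_x^{\eta_x}\;P^\omega_\eta\big(n(\beta)=\eta\big)=\det\big(1-\operatorname{diag}(\zeta)A\big)^{-1}.$$

Put $G=(1-zA)^{-1}$ and $G_o=G(o,o)$. Changing $\zeta_o$ from $z$ to $tz$ is a perturbation of rank one, so

$$\mathbb E\big[t^{n_o(0)}\mid\omega\big]=\frac1{1+(1-t)(G_o-1)}.$$

Given $\omega$, the variable $n_o(0)$ therefore has mean $G_o-1$, and the event $\mathcal O=\{n_o(0)=0\}$ has probability $1/G_o$. Hence, for every function $\Phi\ge0$ of $\omega$,

$$\mathbb E\,\Phi=\mathbb E[\Phi\,G_o;\mathcal O],\qquad \rho_L(z)+1=\mathbb E\,G_o=\mathbb E[G_o^2;\mathcal O]. \tag{2.6}$$

**The environment given the trajectory.** Put $a_x(t)=2s+n_x(t)$, taken right-continuous. The weight $z^{|\eta|}$ and the periodicity constraint depend only on $n$, so they do not affect the conditional law $\mathbb P^n$ of $\omega$. By Poisson marking, this law consists of the following independent pieces.

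- The atoms on $(x,y)$ that move no particle form a Poisson process of intensity $dt\,u^{-1}(1-u)^{a_x(t)-1}du$.
- A jump of $k$ particles from $x$ to $y$ at time $t$ carries an atom with $u\sim\mathrm{Beta}(k,a_x(t))$.

In particular, different oriented bonds and disjoint time intervals are independent under $\mathbb P^n$.

## 3 Duality

In this section the trajectory $n$ is fixed. We state a duality for additional walkers in Section 3.1, prove it in Section 3.2, and draw two consequences in Section 3.3.

### 3.1 Duality relation

Let $\Gamma_1,\dots,\Gamma_M$ be sets of paths on a time interval $[t,t']$, each set having one starting site and one final site. Suppose that $q_x$ of the sets start at $x$ and $q'_x$ end there. Write $\bar\Gamma_j$ for the reversed sets and $(a)_q=\Gamma(a+q)/\Gamma(a)$. Then, for almost every $n$,

$$\prod_x\big(a_x(t)\big)_{q_x}\;\mathbb E^n\prod_jP^\omega(\Gamma_j)=\prod_x\big(a_x(t')\big)_{q'_x}\;\mathbb E^{\bar n}\prod_jP^\omega(\bar\Gamma_j). \tag{3.1}$$

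We shall mostly use this on a finite graph. Cut $[0,\beta]$ into $m\ge2$ slices $I_i=[i\tau,(i+1)\tau]$ of length $\tau=\beta/m$. The vertices are $v=(x,i)\in\Lambda\times\mathbb Z/m\mathbb Z$, with weights $a_v=a_x(i\tau)$. These are well defined because $n$ is periodic.

Sort the paths from $x$ to $y$ during $I_i$ into three classes: no jump, one jump, and at least two jumps. Each non-empty class is an edge $e$ from $e^-=(x,i)$ to $e^+=(y,i+1)$. We call the first two kinds *resting* and *hopping* edges. Put

$$p_e=P^\omega(e),\qquad F_e=\gamma_{e^-}\,p_e,$$

where, given $n$, the $\gamma_v\sim\mathrm{Gamma}(a_v)$ are independent of each other and of $\omega$.

On any finite strongly connected multigraph, call a positive random edge function $F$ a *Gamma flow* if it has the following two properties.

- The sums $F^{\rm out}_v$ over outgoing edges are independent $\mathrm{Gamma}(a_v)$ variables, independent of the ratios $p_e=F_e/F^{\rm out}_{e^-}$.
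- The sums $F^{\rm in}_v$ over incoming edges are independent $\mathrm{Gamma}(a_v)$ variables, independent of the ratios $p^*_e=F_e/F^{\rm in}_{e^+}$.

The second form of the duality is that *our $F$ is a Gamma flow under $\mathbb P^n$.*

### 3.2 Proof of duality

Labelled walkers are reversible with respect to the weight $\prod_x(2s)_{n_x}$. Indeed, for a jump from $x$ to $y$, the rate (2.5) multiplied by $\Gamma(a_x)\Gamma(a_y)$ is $\Gamma(k)\Gamma(a_x-k)\Gamma(a_y)$. The reverse jump gives the same expression.

Apply this to $N$ walkers and to $N+M$ walkers. Both path measures are invariant under time reversal, and the ratio of their initial weights is $\prod_x(a_x(t))_{q_x}$. Disintegrating the second measure with respect to the first $N$ paths gives (3.1).

Since $\mathbb E^n\gamma_v^q=(a_v)_q$, relation (3.1) says that in each slice $(F_e)$ has the same moments as $(\gamma_{e^+}P^{\omega'}(\bar e))$, with $\omega'$ drawn independently from $\mathbb P^{\bar n}$. These variables have exponential tails, so the laws agree. The numbers $P^{\omega'}(\bar e)$ sum to one over the edges entering a vertex, and different slices are independent. This proves the second property of a Gamma flow. The first holds by construction.

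### 3.3 Time reversal and a Ward identity

A Gamma flow remains one when several vertices are identified and their weights are added. This is because a sum of independent Gamma variables is independent of their proportions.

Fix a non-empty set $B\subset\Lambda\setminus\{o\}$ and identify the vertices $(w,0)$, $w\in B$, to one vertex $\partial$. We write $o$ also for $(o,0)$. Within this subsection, $p$ and $p^*$ refer to the new graph. For non-negative integers $q_e$, computing $\mathbb E^n\prod_eF_e^{q_e}$ in two ways gives

$$\prod_v(a_v)_{q^{\rm out}_v}\;\mathbb E^n\prod_ep_e^{q_e}=\prod_v(a_v)_{q^{\rm in}_v}\;\mathbb E^n\prod_e(p^*_e)^{q_e}. \tag{3.2}$$

Let $\pi$ be the invariant measure of the chain $p$, normalized by $\pi_\partial=F_\partial^{\rm out}$. Put $\theta_v=\pi_v/F^{\rm out}_v$, so that $\theta_\partial=1$.

**Time reversal.** We claim that

$$\check F_e:=F_e\,\frac{\theta_{e^-}}{\theta_{e^+}}\quad\text{has the same joint law as }F_e\text{ under }\mathbb P^n. \tag{3.3}$$

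For a family of cycles one has $q^{\rm out}=q^{\rm in}$. By (3.2), the products of $p$ along cycles thus have the same joint law as those of $p^*$. The backward kernel $\check p_e=\pi_{e^-}p_e/\pi_{e^+}$ has the same cycle products as $p$.

A backward kernel is determined by its cycle products. By recurrence, its value at $e$ is the total weight of the cycles that start at $e^+$ and first return there through $e$. Hence $\check p$ and $p^*$ have the same law. Since $\check F_e=F^{\rm out}_{e^+}\check p_e$, this proves (3.3).

**Ward identity.** Let $g$ be the expected number of visits to $o$ before hitting $B$, for the chain $A$ started at $o$. It is a function of $\omega$, and $1/g$ is the probability that the chain $p$ reaches $\partial$ before returning to $o$. We claim that

$$\mathbb E^ng^2\le1+\mathbb E^n\pi_o^2 . \tag{3.4}$$

For $i,j\in\{o,\partial\}$, let $F_{ij}$ be $F_i^{\rm out}$ times the $p$-weight of the non-empty paths from $i$ to $j$ that avoid $o$ and $\partial$ in between. Expand a joint moment of the $F_{ij}$ over paths and apply (3.2). The factors at all other vertices cancel. So $(F_{ij})$ has the same law as the matrix built from $F_j^{\rm in}$ and $p^*$, and it is therefore a Gamma flow on two vertices.

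Put $X=F_{\partial o}$. Then $g=1+F_{oo}/F_{o\partial}$ and $\pi_o=Xg$. The variable $T=X+F_{oo}$ is $\mathrm{Gamma}(a_o)$ and independent of $X/T$ and $F_{o\partial}$. Integration by parts gives $\mathbb E^n[T\partial_T\Phi]=\mathbb E^n[(T-a_o)\Phi]$.

On functions $\Phi(X,g)$ we have $T\partial_T=X\partial_X+(g-1)\partial_g$. Moreover $F_o^{\rm out}$ is independent of $(X,g)$, so $\mathbb E^n[F_{oo}\mid X,g]=a_o(1-1/g)$. Therefore

$$\mathbb E^n[X\Phi]=\mathbb E^n\big[X\partial_X\Phi+(g-1)\partial_g\Phi+a_o\Phi/g\big].$$

Let $\phi(g)=\min(g,K)^2$. Taking first $\Phi=X\phi$ and then $\Phi=\phi$ gives

$$\mathbb E^n[X^2\phi]\ge\mathbb E^n[X\phi]\ge\mathbb E^n[(g-1)\phi'].$$

As $K\to\infty$ we obtain $\mathbb E^n\pi_o^2\ge2\,\mathbb E^n[g(g-1)]\ge\mathbb E^ng^2-1$, which is (3.4).

## 4 Bound on the density

In this section we prove (2.4). By (2.6) and (3.4), the task is essentially to bound $\mathbb E[\pi_o^2;\mathcal O]$. We assume $\beta>1/d$ and $\tau\le1$. Constants never depend on $L$, on $z$ or on the location of $B$.

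### 4.1 Local estimates

For $v=(x,i)$, let $V_v^-$ and $V_v^+$ be the total decrease and the total increase of $\log a_x(t)$ during $I_i$. Put $V_v=V_v^-+V_v^+$ and $\lambda=s/4$. In Appendix A we show that, for every set $S\subset\Lambda\times\mathbb Z/m\mathbb Z$,

$$\mathbb E\prod_{v\in S}\big(e^{2\lambda V_v^-}-1\big)\le(C\tau)^{|S|},\qquad \mathbb E\prod_{v\in S}e^{\lambda V_v}\le C^{|S|}. \tag{4.1}$$

For the hopping edge $e$ from $v=(x,i)$ to $(y,i+1)$, let $\ell_e$ be the sum of $-\log(1-u)$ over the atoms on $(x,y)$ in $I_i$. Let $\ell_v$ be the sum of $\ell_e$ over the $2d$ hopping edges leaving $v$. From $-(1-u)\log(1-u)\le u\le-\log(1-u)$ we get

$$p_e=e^{-\ell_v}\ \ \text{(resting)},\qquad e^{-\ell_v-\ell_{(y,i)}}\,\ell_e\le p_e\le\ell_e\ \ \text{(hopping)}. \tag{4.2}$$

The $\ell_e$ are independent under $\mathbb P^n$. Put $\xi_e=\log\ell_e-\mathbb E^n\log\ell_e$. Appendix B gives

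$$\mathbb E^n\ell_v\le C(\tau+V_v^-),\qquad \mathbb E^ne^{t\ell_v}\le e^{Ct(\tau+V_v^-)}\quad(0\le t\le s), \tag{4.3}$$

$$\mathbb E^ne^{t\xi_e}\le C_{t,\tau}\,e^{|t|V_v}\qquad(-\tau<t\le1). \tag{4.4}$$

The constants in (4.1) and (4.3) depend only on $s$ and $d$. The restriction $t>-\tau$ in (4.4) is the source of the threshold $1/d$.

These bounds imply that a walker does not travel far in one period. If $m$ is large enough, a walker started at $o$ at time $0$ satisfies

$$\mathbb E\,P^\omega(\text{it reaches distance }r\text{ by time }\beta)\le C_m\,e^{-r}. \tag{4.5}$$

To see this, erase loops. Such a walker crosses the bonds of a self-avoiding path $x_0,\dots,x_r$ in order, in slices $i_1\le\dots\le i_r$. A union bound over the atoms used bounds the probability of this by $\prod_j\ell_{(x_{j-1},i_j)}$. By conditional independence, (4.3) and (4.1), this product has expectation at most $(C\tau)^r$. There are at most $(2d)^r(r+1)^m$ choices of path and slices, so (4.5) holds for small $\tau$.

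### 4.2 Moments of the invariant measure

Fix $\kappa>2$ and $\varepsilon>0$ with $\kappa/(2d\beta)\le1-3\varepsilon$. We show that $m$, and then $|B|$, can be chosen so that

$$\mathbb E\prod_{i=0}^{m-1}\theta_{(x_i,i)}^{\,\kappa/m}\le C\qquad\text{for all }x_0,\dots,x_{m-1}\in\Lambda. \tag{4.6}$$

**Currents.** Let $J^x$ be the electric current on the torus, with unit conductances, whose divergence is $\delta_x-1/|\Lambda|$. Its energy is

$$\sum_{\rm bonds}(J^x)^2=\frac1{|\Lambda|}\sum_{k\ne0}\frac1{2\sum_j(1-\cos k_j)}\le C,$$

where $k$ runs over the dual torus. This is where $d\ge3$ enters.

We also have $|J^x|\le1/(2d)$. Indeed, the total current leaving a superlevel set of the potential is at most one. An oriented bond with positive current has at least $2d$ images under the lattice symmetries fixing $x$, and they all leave the same superlevel set.

Put $J_i=J^{x_i}-|B|^{-1}\sum_{w\in B}J^w$. This current has bounded energy. Since the $J^w$ are translates of one another, the Cauchy–Schwarz inequality gives $|J_i|\le1/(2d)+C|B|^{-1/2}$. Summation by parts, together with $\theta_\partial=1$, yields

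$$\log\theta_{(x_i,i)}=\sum_{J_i(x,y)>0}J_i(x,y)\log\frac{\theta_{(x,i)}}{\theta_{(y,i)}}+\frac1{|B|}\sum_{w\in B}\sum_{j=i}^{m-1}\log\frac{\theta_{(w,j)}}{\theta_{(w,j+1)}}.$$

In the first sum, join $(x,i)$ to $(y,i)$ by following the hopping edge to $(y,i+1)$ and then the resting edge backwards. By the definition of $\check F$,

$$\frac\kappa m\sum_i\log\theta_{(x_i,i)}=\sum_ec_e\big(\log\check F_e-\log F_e\big).$$

The coefficients $c_e$ are deterministic and are carried by hopping and resting edges. Note that $\kappa/m=\tau\kappa/\beta$. If $|B|$ is large enough, depending on $m$, then

$$0\le c_e\le(1-2\varepsilon)\tau\ \ \text{(hopping)},\qquad |c_e|\le(2d+1)\tau\ \ \text{(resting)},\qquad\sum_ec_e^2\le C. \tag{4.7}$$

**Centering.** By (3.3), $\log\check F_e$ and $\log F_e$ have the same conditional mean. The sum above is therefore $Y(\check F)-Y(F)$, where

$$Y(F)=\sum_ec_e\big(\log F_e-\mathbb E^n\log F_e\big).$$

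Split $Y(F)=Y'+Y''$, with $Y'=\sum_{\rm hopping}c_e\xi_e$, and put $R=3/\varepsilon$. Hölder's inequality and (3.3) give

$$\mathbb E\,e^{Y(\check F)-Y(F)}\le\big\|e^{-Y'}\big\|_{1/(1-\varepsilon)}\,\big\|e^{Y'}\big\|_R\,\big\|e^{-Y''}\big\|_R\,\big\|e^{Y''}\big\|_R . \tag{4.8}$$

Write $c_v=\sum_{e^-=v}|c_e|$, using the vertices before identification. Then $c_v\le(4d+1)\tau$ and $\sum_vc_v^2\le C$.

**The factors containing $Y'$.** Let $t=-1/(1-\varepsilon)$ or $t=R$. By (4.7), the number $c=tc_e$ lies in $[-(1-\varepsilon)\tau,R\tau]$. On this interval

$$e^{c\xi}\le1+c\xi+Cc^2\big(e^{-(1-\varepsilon/2)\tau\xi}+e^{2R\tau\xi}\big).$$

Take $m$ so large that $2R\tau\le1$ and $4dR\tau\le\lambda$. Then (4.4) gives $\mathbb E^ne^{tc_e\xi_e}\le1+Cc_e^2e^{2R\tau V_v}$. By independence,

$$\mathbb E^ne^{tY'}\le\prod_v\big(1+Cc_v^2\,e^{\lambda V_v}\big).$$

Expanding the product and applying (4.1) gives $\mathbb E\,e^{tY'}\le\prod_v(1+Cc_v^2)\le C$.

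**The factors containing $Y''$.** Write $Y''=\sum_vY''_v$ according to the starting vertex of the edge. Let $\mathcal N(v)$ consist of $v$ and its $2d$ neighbours in the same slice. The variable $Y''_v$ is centered under $\mathbb P^n$, and it depends only on $\gamma_v$ and the atoms leaving $\mathcal N(v)$. By (4.2), $|Y''_v|\le c_vU_v$ with

$$U_v=|\log\gamma_v-\psi(a_v)|+2\sum_{v'\in\mathcal N(v)}\big(\ell_{v'}+\mathbb E^n\ell_{v'}\big).$$

The first term has an exponential moment of order $s$ bounded uniformly in $a_v\ge2s$. Together with (4.3), this gives $t_0=t_0(s,d)>0$ such that

$$\mathbb E^ne^{t_0U_v}\le C\prod_{v'\in\mathcal N(v)}e^{\lambda V_{v'}}.$$

Divide the vertices into $\chi=\chi(d)$ classes, within each of which the sets $\mathcal N(v)$ are disjoint. Take $m$ so large that $(4d+1)\tau R\chi\le t_0/2$. Expanding the exponential to second order gives

$$\mathbb E^ne^{\pm R\chi Y''_v}\le1+Cc_v^2\prod_{v'\in\mathcal N(v)}e^{\lambda V_{v'}}.$$

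Within one class the $Y''_v$ are conditionally independent, so (4.1) applies as before. Hölder's inequality over the classes then gives $\mathbb E\,e^{\pm RY''}\le C$. All four factors in (4.8) are bounded, and (4.6) follows.

### 4.3 Proof of the bound

Fix $m$ and $|B|$ so that (4.5) and (4.6) hold. For $0\le i<m$ put

$$T_{x,i}=\gamma_{(x,i)}\,P^\omega(\text{a walker at }x\text{ at time }i\tau\text{ is at }o\text{ at time }\beta).$$

By the invariance of $\pi$, we have $\pi_o=\sum_xT_{x,i}\,\theta_{(x,i)}$ for every $i$. We multiply these $m$ identities, each raised to the power $2/m\le1$, and obtain

$$\pi_o^2\le\sum_{x_0,\dots,x_{m-1}}\ \prod_iT_{x_i,i}^{2/m}\,\theta_{(x_i,i)}^{2/m}. \tag{4.9}$$

Choose an integer $j$ with $2/\kappa+2/j\le1$. On $\mathcal O$ we have $a_o=2s$, so (3.1) gives

$$\mathbb E^nT_{x,i}^j\le(2s)_j\;\mathbb E^{\bar n}P^\omega(\text{a walker from }o\text{ is at }x\text{ at time }\beta-i\tau).$$

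Since $\bar n$ has the law of $n$, estimate (4.5) yields $\mathbb E[T^j_{x,i};\mathcal O]\le Ce^{-|x|}$, where $|x|$ is the distance to $o$. Hölder's inequality in (4.9), with (4.6), now gives

$$\mathbb E[\pi_o^2;\mathcal O]\le C\Big(\sum_xe^{-2|x|/(mj)}\Big)^m\le C.$$

By (3.4), $\mathbb E[g^2;\mathcal O]\le C$. Using (2.6) twice and the Cauchy–Schwarz inequality,

$$\mathbb E\,g=\mathbb E[g\,G_o;\mathcal O]\le C\sqrt{\rho_L(z)+1}.$$

Splitting the visits to $o$ at the first hit of $B$ gives $G_o\le g+\sum_{w\in B}G(w,o)$. By translation invariance, $\sum_w\mathbb E\,G(w,o)=1/(1-z)$. The location of $B$ is still free, so we let it consist of the sites $w\ne o$ with the smallest values of $\mathbb E\,G(w,o)$. Then

$$\rho_L(z)+1\le C\sqrt{\rho_L(z)+1}+\frac{|B|}{(|\Lambda|-1)(1-z)}.$$

The left side is finite, since $G_o\le1/(1-z)$. This proves (2.4).

## 5 The phase diagram

### 5.1 The critical density

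For $\beta>1/d$, relations (2.3) and (2.4) give $\rho_c\le C_0$.

For the rest of (a), let $\beta\le2/d$ and suppose that $\rho_c<\bar\rho<\infty$. The constants below depend only on $\bar\rho$, $s$ and $d$. Fix $z<1$ and take $L$ so large that $\rho_L(z)\le\bar\rho$.

Let $K$ be the total number of particles that leave $o$ during the period. Its mean is $\beta$ times the Gibbs expectation of the matrix with entries $k\sqrt{r(\eta,\eta')r(\eta',\eta)}$, taken over jumps of $k$ particles out of $o$. From (2.5) we have $\sum_kk\varphi(k,n)=n/(2s)$. The inequality between geometric and arithmetic means then bounds the quadratic form of this matrix by $\sum_{y\sim o}(n_o+n_y)/(4s)$. Hence $\mathbb EK\le\beta d\bar\rho/s$, and

$$\mathbb P\big(n_o(0)\le4\bar\rho,\ K\le C\big)\ge\tfrac12 .$$

The density of a trajectory, with respect to its jump times, is proportional to

$$z^N\exp\Big(-2d\sum_x\int_0^\beta h(n_x(t))\,dt\Big)\prod_{\rm jumps}\varphi\big(k,n_x(t-)\big).$$

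Add $j\ge1$ particles that stay at $o$ throughout. This map is injective and preserves the jump times. We have $h(n+j)-h(n)\le h(j)\le\log j+C$. Moreover $k\varphi(k,n)$ is a product of $k$ factors $l/(l+2s-1)$ with $l\ge1$, so $\varphi(k,n+j)/\varphi(k,n)\ge c^k$ for some $c>0$. Applying the map to the event above gives

$$\mathbb P\big(j\le n_o(0)\le j+4\bar\rho\big)\ge c'z^jj^{-2d\beta}.$$

Multiply by $j$ and sum. The left side sums to at most $(4\bar\rho+1)\bar\rho$. Letting $z\uparrow1$, we find

$$\sum_{j\ge1}j^{1-2d\beta}\le C(\bar\rho,s,d).$$

This is impossible when $\beta\le1/d$. For fixed $\bar\rho$ it also fails when $\beta$ is close enough to $1/d$. Part (a) is proved.

### 5.2 The order parameter

The Hilbert space is a direct sum of unitary lowest weight representations, on each of which $\mathcal H$ is constant. In each of them a hyperbolic rotation takes $\mu S_0-\nu S_1$ to $\alpha S_0$, where $\alpha=\sqrt{\mu^2-\nu^2}$. The partition function thus depends only on $\alpha$. Differentiating in $\mu$ and $\nu$, and writing $M=\rho_L(e^{-\alpha})+s$, we get

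$$\rho+s=\frac\mu\alpha M,\qquad\sigma_L=\frac\nu\alpha M,\qquad\sigma_L^2=(\rho+s)^2-M^2. \tag{5.1}$$

For fixed $\nu$, the quantity $\mu M/\alpha$ decreases strictly from $\infty$ to $s$ as $\mu$ increases. So $\mu$ is uniquely determined by $\rho$.

From (5.1), $\alpha\ge s\nu/(\rho+s)$ uniformly in $L$. As $\rho_L$ is increasing, (2.3) gives $\limsup_LM\le\rho_c+s$. Hence

$$\liminf_L\sigma_L^2\ge(\rho+s)^2-(\rho_c+s)^2 .$$

Conversely, fix $\delta>0$. If $\sigma_L\ge\delta$, then $\alpha\le\nu(\rho+s)/\delta$. In all cases, therefore,

$$\sigma_L^2\le\max\Big\{\delta^2,\ (\rho+s)^2-\big(\rho_L(e^{-\nu(\rho+s)/\delta})+s\big)^2\Big\}.$$

Let $L\to\infty$, then $\nu\downarrow0$ using (2.3), and finally $\delta\downarrow0$. This proves (b).

### 5.3 Occupation of the zero mode

Let $Q$ be an operator that lowers the particle number by one. Since $S_+$ commutes with $\mathcal H$, repeated use of the cyclicity of the trace gives

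$$\operatorname{tr}_N\big(S_+Qe^{-\beta\mathcal H}\big)=\sum_{j<N}\operatorname{tr}_j\big([Q,S_+]e^{-\beta\mathcal H}\big).$$

Put $D_N=\sum_{j<N}Z_j/Z_N$. On one site,

$$[b_x,S_+^{[x]}]=(n_x+1)\sqrt{n_x+2s}-n_x\sqrt{n_x-1+2s}\ge\sqrt{2s}.$$

The choices $Q=b$ and $Q=S_-$ therefore give

$$\langle S_+b\rangle_N\ge\sqrt{2s}\,|\Lambda|D_N,\qquad\langle S_+S_-\rangle_N\le2(N+s|\Lambda|)D_N .$$

By the Cauchy–Schwarz inequality, $\langle S_+b\rangle_N^2\le\langle S_+S_-\rangle_N\langle b^\dagger b\rangle_N$. In the other direction, $e^{-\beta\mathcal H}$ has non-negative entries, and the entries of $S_-$ dominate those of $\sqrt{2s}\,b$. Hence $2s\langle b^\dagger b\rangle_N\le\langle S_+S_-\rangle_N$. Altogether,

$$\frac{s|\Lambda|}{N+s|\Lambda|}\,D_N\le N_0\le\frac{N+s|\Lambda|}{s|\Lambda|}\,D_N. \tag{5.2}$$

If $\rho\le\rho_c$, then $f$ is strictly increasing on $[0,\rho]$. For any $\delta>0$, the terms of $D_N$ with $j\le N-\delta|\Lambda|$ are exponentially small, and the others are at most one. Thus $D_N=o(N)$.

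Now let $\beta>1/d$ and $\rho>\rho_*:=8C_0$, and choose $1-z=8C_0/N$. By (2.4), the mean number of particles at fugacity $z$ is at most $N/4$ for large $L$. Markov's inequality and the monotonicity of $Z_j$ give

$$\sum_{j<N}Z_j\ge3\sum_{j\ge N}z^jZ_j\ge\frac{3z^N}{1-z}\,Z_N .$$

So $\liminf D_N/N\ge3e^{-8C_0}/(8C_0)$. With (5.2), this proves (c).

## 6 Conclusion and outlook

We have used the stochastic form of the non-compact Heisenberg Hamiltonian to find the exact range of temperatures at which the associated Bose gas condenses, together with the law by which order sets in. Given the environment, the particles form an ideal gas. Given the particles, the environment has independent parts and inherits the duality of the harmonic process. Identity (2.6) passes from one description to the other.

Some questions remain. We have no formula for $\rho_c(\beta)$ and have not determined its behaviour as $\beta\to\infty$. For $\rho_c<\rho\le\rho_*$ we have proved symmetry breaking in Bogoliubov's sense, but not macroscopic occupation of the zero mode without a field. It would also be interesting to treat the quadratic $\mathfrak{sl}(2)$ magnet, to which the environment of Section 2.3 does not apply.

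## Appendix A. Derivation of (4.1)

Consider a jump of $k$ particles from $x$ to $y$ after which $a_x=a$, and give it the weight $w=(1+k/a)^{s/2}-1$. Let $W_{xy}$ be the matrix with entries $w\sqrt{r(\eta,\eta')r(\eta',\eta)}$ over such jumps $\eta\to\eta'$. We first show that $\|W_{xy}\|\le C(s)$.

By the Cauchy–Schwarz inequality with the weights $(1+k/a)^{\pm s}$, it is enough to bound uniformly the two sums

$$\sum_{\eta'}r(\eta,\eta')\,w\,(1+k/a)^s,\qquad\sum_\eta r(\eta',\eta)\,w\,(1+k/a)^{-s}.$$

We use the elementary bounds

$$w\le\frac{Ck}{a+k}\Big(1+\frac ka\Big)^{s/2},\qquad\varphi(k,n)\le\frac Ck\Big(1-\frac k{n+2s}\Big)^{2s-1}.$$

The second holds because $\Gamma(j+2s)/\Gamma(j+1)$ is comparable to $(j+2s)^{2s-1}$ for $j\ge0$.

In the first sum $c=a+k=\eta_x+2s$ is fixed. The sum is at most

$$\frac Cc\sum_{k\le c-2s}(1-k/c)^{s/2-1}\le C.$$

In the second sum $a$ and $c=\eta'_y+2s$ are fixed. The sum is at most

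$$C\sum_{k\le c-2s}(1-k/c)^{2s-1}\frac{a^{s/2}}{(a+k)^{1+s/2}}.$$

For $k\le c/2$ the first factor is bounded and the second has a bounded sum. For $k>c/2$ the second factor is at most $2/c$, and the first sums to at most $Cc$. This proves the bound on $\|W_{xy}\|$.

Now $e^{2\lambda V_v^-}-1$ is the sum of $\prod w$ over the non-empty sets of jumps leaving $x$ during $I_i$. Selecting jumps at given times inserts the matrices $W_{xy}$ into the trace at those times. In each sector, Hölder's inequality for traces gives

$$\big|\operatorname{tr}_N\big(e^{-t_0\mathcal H}W_1e^{-t_1\mathcal H}\cdots W_je^{-t_j\mathcal H}\big)\big|\le Z_N\prod_i\|W_i\|,\qquad t_0+\dots+t_j=\beta .$$

Different vertices involve different jumps. Integrating over the times and summing over the neighbours, each $v\in S$ contributes a factor of at most $\sum_{j\ge1}(C\tau)^j/j!\le C'\tau$. This is the first bound in (4.1).

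It implies $\mathbb E\prod_{v\in S}e^{2\lambda V_v^-}\le C^{|S|}$. The same holds for $V^+$ by time reversal, and the Cauchy–Schwarz inequality gives the second bound.

## Appendix B. Derivation of (4.3) and (4.4)

Let $e$ be the hopping edge from $v=(x,i)$ to $(y,i+1)$. From the description of $\mathbb P^n$ in Section 2.3, for $t>-2s$,

$$\mathbb E^ne^{-t\ell_e}=\exp\Big(-\int_{I_i}\big[\psi(a_x(t')+t)-\psi(a_x(t'))\big]dt'\Big)\prod_{\rm jumps}\ \prod_{l=0}^{k-1}\frac{a+l}{a+l+t}. \tag{B.1}$$

The product runs over the jumps from $x$ to $y$ in $I_i$. Here $k$ is the size of the jump and $a$ is the value of $a_x$ after it.

For $0\le t\le s$ we have $\psi(a)-\psi(a-t)\le t\psi'(s)$ and $(a+l)/(a+l-t)\le e^{2t/(a+l)}$. Also $\sum_{l<k}(a+l)^{-1}\le C\log(1+k/a)$. These give the exponential bound in (4.3), and Jensen's inequality gives the bound on the mean.

For (4.4), let $K$ be the number of particles that jump from $x$ to $y$ in $I_i$. Let $\bar a$ be the maximum of $a_x$ on $I_i$, so that its minimum is at least $\bar ae^{-V_v}$. Put $\tilde\ell=\bar a\,\ell_e/(\tau+K)$. Since $1/a\le\psi'(a)\le C/a$ for $a\ge2s$, formula (B.1) gives

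$$\mathbb E^n\tilde\ell\le Ce^{V_v},\qquad\mathbb E^ne^{-t\tilde\ell}\le\Big(1+\frac t{\tau+K}\Big)^{-(\tau+K)}\le\Big(1+\frac t\tau\Big)^{-\tau}\quad(t\ge0).$$

For $0<q<\tau$ it follows that

$$\mathbb E^n\tilde\ell^{-q}\le\frac1{\Gamma(q)}\int_0^\infty t^{q-1}(1+t/\tau)^{-\tau}dt=C_{q,\tau}<\infty .$$

By Jensen's inequality, $-C_\tau\le\mathbb E^n\log\tilde\ell\le C+V_v$, and $\mathbb E^n\tilde\ell^{\,q}\le(Ce^{V_v})^q$ for $0\le q\le1$. Since $\xi_e=\log\tilde\ell-\mathbb E^n\log\tilde\ell$, these bounds give (4.4).
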